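\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SP}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\inv}{inv}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title[Newforms for symplectic and even orthogonal groups]{Local Newforms for Symplectic and Even Orthogonal Groups via Theta Lifts}
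\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a theory of local newforms for $\SP_{2n}$ and for quasi-split even special orthogonal groups over a $p$-adic field with $p$ odd. For $\SP_{2n}$, a vector of level $m$ is an embedding of a Weil representation of $\SP_{2n}(\oo/\pp^m)$. Every generic representation has a unique newform up to scalars, its level is the Artin conductor of the quadratically twisted $L$-parameter, and the oldforms have an explicit basis. Uniqueness and the formula for the level hold for every irreducible representation that has a vector of some level.
\end{abstract}

\maketitle

\section{Introduction}
Casselman \cite{Ca} and Jacquet--Piatetski-Shapiro--Shalika \cite{JPSS} showed that a generic representation of $\GL_n$ over a $p$-adic field contains a distinguished line. It is the first nonzero space of invariants for a decreasing family of compact open subgroups, and it appears exactly at the conductor. The higher levels were described by Reeder \cite{Re}. Such theories of newforms have since been found for $\mathrm{PGSp}_4$ \cite{RS} and for unramified unitary groups \cite{AOY,Ch0,At}. For $\SO_{2n+1}$, which we do not consider here, see Gross \cite{Gr}, Tsai \cite{Ts} and Cheng \cite{Ch1,Ch2}. For symplectic groups, the results known to us are in rank one: they concern $\mathrm{SL}_2$ \cite{LaR} and its double cover \cite{Is}. We know of no newform theory for $\SP_{2n}$ or $\SO_{2n}$ of general rank.

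Our purpose is to supply one for both families, when $p$ is odd. Fix $c\in F^\times$ of valuation $\kappa\in\{0,1\}$, with associated quadratic character $\chi_c$. It determines a Whittaker datum of $\SP_{2n}$ and, for each $m\equiv\kappa \bmod 2$, a Weil representation of $\SP_{2n}(\oo/\pp^m)$ of dimension $q^{mn}$. Let $\sigma$ be an irreducible representation of $\SP_{2n}(F)$ that is generic for this datum, and let $a$ be the Artin conductor of $\phi_\sigma\otimes\chi_c$. We show that the space of $\SP_{2n}(\oo)$-maps from this Weil representation to $\sigma$ has dimension
\[
0\quad\text{if } m<a,\qquad\qquad \binom{n+d}{n}\quad\text{if } m=a+2d.
\]
The newform, of level $a$, is a test vector for the Whittaker functional, and Hecke operators applied to it give a basis at every level. A non-generic $\sigma$ either has no vectors of any level, or again has a unique newform, of level $a$. The same statements hold for quasi-split $\SO_{2n+2}$, with invariants under the discriminant kernel of a lattice whose discriminant group is $\oo/\pp^m$. The precise results are Theorems \ref{mainO} and \ref{mainSp}.

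The use of theta lifts is taken from Chen--Zou \cite[\S5]{CZ}. They transport a classification across the almost equal rank theta correspondence. Our counting argument resembles theirs: they find the size of an unknown packet by lifting to two neighbouring spaces, one giving an upper bound and the other a lower bound. We place a quadratic space $V$ of dimension $2n+2$ between split spaces $V^-\subset V\subset V^+$. The Weil representation of $V^+$ bounds the vectors of each level in $\sigma$ from above, that of $V^-$ bounds them from below, and the bounds agree. The same two spaces settle the case of $\SO(V)$. As in \cite{CZ}, the link with the $L$-parameter is made through $\gamma$-factors.

Several other ideas are borrowed. The closest work is that of Atobe \cite{At}, who defined newforms for tempered representations of $\mathrm U_{2n}$ using Jacobi groups and constructed them by theta lifting from $\mathrm U_{2n+1}$. Our spaces for $\SP_{2n}$ are local analogues of Jacobi forms, whose index plays the role of a level in Skoruppa--Zagier \cite{SZ}. Our subgroups of $\SO(V)$ are modelled on those of Gross, and discriminant kernels occur as stabilizers of a vector in a larger lattice in Murase--Sugano \cite{MSu}. Gan--Gross--Prasad multiplicities were applied to newforms in \cite{AOY,Da,Ch1}, and finite generation was applied to branching laws in \cite{Pr}. Reading the level off a functional equation goes back to \cite{JPSS}.

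Sections 2 and 3 fix the groups and recall facts on theta lifts. The theorems are stated in Section 4. We construct orthogonal newforms in Section 5 and determine their level in Section 6. Section 7 transfers these results to symplectic groups, and Section 8 treats the symplectic Whittaker functional. Appendix A contains two lemmas on Hecke modules.

\section*{Notation}
Throughout, $F$ is a finite extension of $\mathbb Q_p$ with $p$ \emph{odd}. Its ring of integers is $\oo$, with maximal ideal $\pp=\varpi\oo$, and $q=|\oo/\pp|$. We fix a character $\psi$ of $F$ that is trivial on $\oo$ but not on $\pp^{-1}$. We also fix $n\ge1$ and $c\in F^\times$ of valuation $\kappa\in\{0,1\}$, and put $\chi_c=(\cdot,c)_F$. Representations are smooth and complex. A group written as a subscript denotes coinvariants. For $\lambda\in\mathbb Z^n$ put $\varpi^\lambda=\mathrm{diag}(\varpi^{\lambda_1},\dots,\varpi^{\lambda_n})$.

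Let $U_r\subset P_r\subset\GL_r(F)$ be the upper unipotent and the mirabolic subgroup, and let $\psi$ also denote the standard generic character of $U_r$. We shall use the following fact \cite[\S5]{BZ}:
\begin{equation}\label{kirillov}
\text{every nonzero subrepresentation of $\Ind_{U_r}^{P_r}\psi$ contains $\ind_{U_r}^{P_r}\psi$.}
\end{equation}

\section{Orthogonal and symplectic groups}
\subsection{Orthogonal spaces}
For a quadratic form $Q$ we write $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$. Let $V^+$ be the orthogonal sum of a line $Fv_\circ$ with $Q(v_\circ)=1$ and of hyperbolic planes $Fv_i+Fv_i^*$ for $0\le i\le n$, where $v_i,v_i^*$ are isotropic and $\langle v_i,v_i^*\rangle=1$. Put
\[
e=cv_0+v_0^*,\qquad e'=-cv_0+v_0^*,\qquad V=e^\perp,\qquad V^-=\{v_0,v_0^*\}^\perp .
\]
Then $Q(e)=c=-Q(e')$, and there are orthogonal decompositions
\[
V^+=V\oplus Fe,\qquad V=V^-\oplus Fe'.
\]
The space $V$ has dimension $2n+2$ and discriminant character $\chi_c$. We put
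\[
H=\SO(V^-)\ \subset\ G=\SO(V)\ \subset\ \SO(V^+).
\]

Let $X$ be the span of $v_1,\dots,v_n$, and regard $\GL(X)=\GL_n(F)$ as a Levi subgroup of $H$. We write $t_j\in H$ for the scalar $\varpi^{-j}\in\GL(X)$. Let $U$ be the unipotent radical of the Borel subgroup of $G$ stabilizing the flag defined by $v_1,\dots,v_n$. Put $U_H=U\cap H$, and let $\delta_H$ be the modular character of the corresponding Borel subgroup of $H$. We use the generic character
\[
\mu(u)=\psi\bigl(\langle uv_2,v_1^*\rangle+\dots+\langle uv_n,v_{n-1}^*\rangle+\langle uv_0,v_n^*\rangle\bigr),\qquad u\in U.
\]
Every quasi-split special orthogonal group in $2n+2$ variables, together with a Whittaker datum, is isomorphic to $(G,\mu)$ for some $c$. For $G$, \emph{generic} means $\mu$-generic. Given a nonzero $\ell\in\Hom_U(\pi,\mu)$, we write $W_\xi(g)=\ell(\pi(g)\xi)$.

\subsection{Lattices and compact subgroups}
Let $\LL^\pm$ be the set of self-dual lattices in $V^\pm$. Since $p$ is odd, $\SO(V^\pm)$ acts transitively on it. Let $\Lambda^\pm\in\LL^\pm$ be spanned by the given basis, and let $K^-\subset H$ be the stabilizer of $\Lambda^-$. For $j\geq 0$ put
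\[
L_j=\Lambda^-\oplus\pp^je',\qquad K_j=\{g\in G\mid (g-1)L_j^\vee\subset L_j\}.
\]
Here $L_j^\vee=\Lambda^-\oplus\pp^{-j-\kappa}e'$ is the dual lattice, so $L_j^\vee/L_j\cong\oo/\pp^{\kappa+2j}$. We call $\kappa+2j$ the \emph{level} of $K_j$.

The \emph{depth} of $\Lambda\in\LL^+$ is the least integer $j$ with $\varpi^je\in\Lambda$. It is non-negative because $Q(\Lambda)\subset\oo$. For $\Lambda'\in\LL^-$ and $j\ge0$, the lattice
\[
\iota_j(\Lambda')=\pp^{-j}v_0\oplus\Lambda'\oplus\pp^jv_0^*
\]
has depth $j$.

\begin{lemma}\label{orbits}
\begin{enumerate}[(i)]
\item $G$ acts transitively on the lattices of depth $j$.
\item The stabilizer of $\iota_j(\Lambda^-)$ in $G$ is $K_j$.
\item The groups $K_j$ decrease, and their intersection is $K^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Lambda$ have depth $j$. It is self-dual and spanned by isotropic vectors, and $\varpi^je$ is primitive in it. So there is an isotropic $v\in\Lambda$ with $\langle v,\varpi^je\rangle=1$. Then $v$ and $v^*=\varpi^je-c\varpi^{2j}v$ form a hyperbolic pair. Their orthogonal complement in $\Lambda$ is isometric to $\Lambda^-$, by Witt cancellation. Hence there is an isometry $\iota_j(\Lambda^-)\to\Lambda$ with $\varpi^{-j}v_0\mapsto v$ and $\varpi^jv_0^*\mapsto v^*$. It fixes $e$, and its determinant can be corrected by $-1_{V^-}$. This proves (i).

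The lattice $\iota_j(\Lambda^-)$ meets $V$ in $L_j$, and its orthogonal projection to $V$ is $L_j^\vee$. For $g\in G$ the map $g-1$ kills $e$ and has image in $V$, so (ii) follows. In (iii), the groups decrease because the $L_j$ do. An element of every $K_j$ fixes $e'$, so it lies in $H\cap K_0=K^-$.
\end{proof}

\subsection{Symplectic space}
Let $W$ be a symplectic space of dimension $2n$ with a fixed symplectic basis, and let $A$ be the lattice spanned by this basis. We write
\[
\mathbf m(a)=\begin{pmatrix}a&\\&{}^ta^{-1}\end{pmatrix},\qquad
\mathbf n(b)=\begin{pmatrix}1&b\\&1\end{pmatrix},\qquad
\bar{\mathbf n}(b)=\begin{pmatrix}1&\\b&1\end{pmatrix}
\]
for $a\in\GL_n(F)$ and symmetric $b$. The elements $\mathbf m(u)\mathbf n(b)$ with $u\in U_n$ form a maximal unipotent subgroup $U_W$, with generic character
\[
\mu_W(\mathbf m(u)\mathbf n(b))=\psi(u)\,\psi(-cb_{nn}).
\]
For $\SP(W)$, \emph{generic} means $\mu_W$-generic. Every Whittaker datum arises from some $c$. Let $\Mp(W)$ be the metaplectic double cover. We regard $K_W=\SP(A)$ as a subgroup of it through the standard splitting.

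\subsection{Hecke algebras}\label{hecke}
The elementary divisors of one lattice of $\LL^+$ with respect to another are $1,\varpi^{\pm\lambda_0},\dots,\varpi^{\pm\lambda_n}$, with $\lambda_0\ge\dots\ge\lambda_n\ge0$. We then write $\inv(\Lambda,\Lambda')=\lambda$. This relation is symmetric, and it implies $\varpi^{\lambda_0}\Lambda\subset\Lambda'$. The operators
\[
(T_\lambda\Phi)(\Lambda)=\sum_{\inv(\Lambda,\Lambda')=\lambda}\Phi(\Lambda')
\]
on functions on $\LL^+$ form a basis of the spherical Hecke algebra $R^+$ of $\SO(V^+)$. In the same way, the spherical Hecke algebra $R^-$ of $H$ has a basis $T_\lambda$ indexed by $\lambda_1\ge\dots\ge\lambda_n\ge0$. So does the genuine spherical Hecke algebra $\HH$ of $(\Mp(W),K_W)$, with $T_\lambda$ supported over $K_W\mathbf m(\varpi^\lambda)K_W$.

For each of the three algebras, the subscript $\le d$ denotes the span of those $T_\lambda$ whose largest part is at most $d$. Thus
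\[
\dim R^-_{\le d}=\dim\HH_{\le d}=\binom{n+d}{n}.
\]
The Satake isomorphism identifies each algebra with the ring of symmetric polynomials in the $x_i+x_i^{-1}$, where $0\le i\le n$ for $R^+$ and $1\le i\le n$ otherwise. In particular each is a polynomial ring. Since the Satake isomorphism is triangular, the subspace $\le d$ consists of the polynomials of degree at most $d$ in the elementary symmetric functions.

\section{Theta correspondence}
\subsection{Weil representations}\label{weil}
For a quadratic space $E$, let $\omega_E$ be the Weil representation of $\mathrm O(E)\times\Mp(W)$ on $\mathscr S(E^n)$ attached to $\psi$, with $\mathrm O(E)$ acting linearly. It factors through $\SP(W)$ when $\dim E$ is even. The Heisenberg group of $E\otimes W$ acts on the same space, and $\omega_{E\oplus E'}=\omega_E\otimes\omega_{E'}$. We write $-E$ for $E$ with the opposite form.

If $\Lambda\subset E$ is a finitely generated $\oo$-module with $Q(\Lambda)\subset\oo$, then the compact group $\Lambda\otimes A$ acts on $\omega_E$ through the Heisenberg group. If $\Lambda$ is a self-dual lattice, its invariants are the multiples of the characteristic function $\varphi_\Lambda$ of $\Lambda^n$.

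We abbreviate $\omega_{Fe}$ to $\omega_c$ and realize it on $\mathscr S(F^n)$. Then $\mathbf n(b)$ acts by multiplication by $\psi(c\,xb\,{}^tx)$, and $\mathbf m(a)$ acts by a scalar multiple of $\varphi(x)\mapsto\varphi(xa)$. Let $S_j\subset\omega_c$ be the space of invariants of $\pp^je\otimes A$. Explicitly,
\[
S_j=\{\text{functions on }(\pp^{-j-\kappa}/\pp^j)^n\}.
\]
It is stable under $K_W$, and it is a Weil representation of $\SP_{2n}(\oo/\pp^{\kappa+2j})$.

\subsection{Some known results}
The first lemma is the unramified theta correspondence.

\begin{lemma}\label{unramified}
Let $E$ be $V^+$ or $-V^-$, let $R$ be $R^+$ or $R^-$ accordingly, and let $\Lambda\subset E$ be self-dual.
\begin{enumerate}[(i)]
\item The space $\omega_E^{K_W}$ is spanned by the $\varphi_{\Lambda'}$ with $\Lambda'$ self-dual. The space $\omega_E^{\mathrm O(\Lambda)}$ is generated by $\varphi_\Lambda$ under $\Mp(W)$.
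\item There is a homomorphism $r_E:R\to\HH$ with $T\varphi_\Lambda=r_E(T)\varphi_\Lambda$. If the Satake isomorphism of $\HH$ is normalized using $\psi$ and the discriminant of $E$, then $r_{-V^-}$ is the identity and $r_{V^+}$ is the specialization $x_0=q^{1/2}$.
\item For $E=-V^-$, no nonzero element of $\HH$ kills $\varphi_\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is Howe's theorem \cite[Ch.~5, I.4]{MVW}. For (ii), see \cite[Ch.~5, I.11]{MVW}, \cite{Ra} and \cite{Ku}. When $\dim E=2n+1$, every spherical irreducible genuine representation of $\Mp(W)$ corresponds to a spherical representation of $\mathrm O(E)$ \cite{GS}. By (i), $\varphi_\Lambda$ has nonzero image in each of these quotients of $\omega_E$. This gives (iii).
\end{proof}

By (ii) and Subsection \ref{hecke},
\begin{equation}\label{filtered}
r_{V^+}(R^+_{\le d})=\HH_{\le d}.
\end{equation}

We write $\phi_\sigma$ and $\phi_\pi$ for the $L$-parameters of $\sigma\in\Irr(\SP(W))$ and $\pi\in\Irr(G)$ \cite{Ar,AG}. They are viewed as representations of the Weil--Deligne group, of dimensions $2n+1$ and $2n+2$. Let $\Theta(\sigma)=(\sigma^\vee\otimes\omega_V)_{\SP(W)}$ be the big theta lift of $\sigma$ to $\mathrm O(V)$. It has finite length \cite{Ku}. A similitude of $W$ with factor $-1$ takes $\sigma^\vee$ to $\sigma$ \cite[Ch.~4, II.1]{MVW} and $\omega_V$ to $\omega_{-V}$. Hence
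\begin{equation}\label{bigtheta}
\Theta(\sigma)\cong(\sigma\otimes\omega_{-V})_{\SP(W)}.
\end{equation}
Let $\epsilon\in\mathrm O(V)$ be the reflection in $v_\circ$. It normalizes $U$ and each $K_j$, and it fixes $\mu$.

\begin{lemma}\label{theta}
Let $\sigma\in\Irr(\SP(W))$.
\begin{enumerate}[(i)]
\item If $\Theta(\sigma)\ne0$, it has a unique irreducible quotient $\theta(\sigma)$, which is self-dual. Each irreducible constituent $\pi$ of $\theta(\sigma)|_G$ has parameter $(\phi_\sigma\otimes\chi_c)\oplus1$. It is tempered if $\sigma$ is.
\item The space $\Hom_U(\Theta(\sigma),\mu)$ is zero if $\sigma$ is not generic. If $\sigma$ is generic, it is a line on which $\epsilon$ acts trivially.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), see \cite[Proposition C.4, Theorem C.5]{GI}, \cite[\S4]{AG} and \cite[Ch.~4, II.1]{MVW}. Part (ii) follows from the isomorphism $(\omega_V)_{U,\mu}\cong\ind_{U_W}^{\SP(W)}\mu_W$ of \cite{GRS,MS}. In the mixed model attached to $X$, this isomorphism is built from evaluation at points whose components in $Fv_\circ+Fe'$ are multiples of $e'$. So $\epsilon$ acts trivially.
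\end{proof}

\section{Local newforms}
For a representation $\phi$ of the Weil--Deligne group, define the conductor $a(\phi)$ and the polynomial $P_\phi$ by
\[
\varepsilon(s,\phi,\psi)=\varepsilon(\tfrac12,\phi,\psi)\,q^{a(\phi)(1/2-s)},\qquad L(s,\phi)=P_\phi(q^{-s})^{-1}.
\]
We write $s_\lambda$ for the character of $\GL_n(\C)$ with highest weight $\lambda$.

\subsection{Even orthogonal groups}
By Lemma \ref{orbits}(iii) and compactness, for every representation $\pi$ of $G$ the $R^-$-module $\pi^{K^-}$ is the increasing union of the spaces $\pi^{K_j}$.

\begin{theorem}\label{mainO}
Let $\pi\in\Irr(G)$ and $a=a(\phi_\pi)$.
\begin{enumerate}[(1).]
\item $\pi^{K_j}=0$ if $\kappa+2j<a$.
\item \textbf{(Newforms and oldforms)} Suppose that $\pi^{K_j}\neq0$ for some $j$. Then $a=\kappa+2j_0$ for an integer $j_0\ge0$, the space $\pi^{K_{j_0}}$ is a line $\C\xi_0$, and
\[
\pi^{K_{j_0+d}}=R^-_{\le d}\,\xi_0\qquad(d\ge0).
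\]
\item If $\pi$ is generic, the hypothesis of (2) holds and $\dim\pi^{K_{j_0+d}}=\binom{n+d}{n}$.
\item If $\pi$ is tempered and not generic, then $\pi^{K_j}=0$ for all $j$.
\item \textbf{(Whittaker function)} If $\pi$ is generic, then $W_{\xi_0}(t_{j_0})\ne0$ and
\[
\sum_{\lambda_1\ge\dots\ge\lambda_n\ge0}\frac{W_{\xi_0}(\varpi^\lambda t_{j_0})}{W_{\xi_0}(t_{j_0})}\,\delta_H^{-1/2}(\varpi^\lambda)\,s_\lambda(x)
=\frac{\prod_{i\le k}(1-q^{-1}x_ix_k)}{\prod_iP_{\phi_\pi}(q^{-1/2}x_i)}.
\]
\end{enumerate}
\end{theorem}

\subsection{Symplectic groups}
For a representation $\sigma$ of $\SP(W)$, put
\[
J(\sigma)=(\sigma\otimes\omega_c)^{K_W},\qquad J_j(\sigma)=(\sigma\otimes S_j)^{K_W}=\Hom_{K_W}(S_j^\vee,\sigma).
\]
We call $J_j(\sigma)$ the space of \emph{vectors of level $\kappa+2j$}. The vectors of level $0$ are the spherical vectors of $\sigma$. The $\HH$-module $J(\sigma)$ is the increasing union of the $J_j(\sigma)$.

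Let $z_j\in\Mp(W)$ be a lift of $\mathbf m(\varpi^{-j-\kappa})$, and put $\mathbf e=(0,\dots,0,1)\in F^n$. If $\ell$ is a nonzero element of $\Hom_{U_W}(\sigma,\mu_W)$, we define a functional on $\sigma\otimes\omega_c$ by
\[
\widetilde\ell(\xi\otimes\varphi)=\ell(\xi)\,\varphi(\mathbf e).
\]

\begin{theorem}\label{mainSp}
Let $\sigma\in\Irr(\SP(W))$ and $a=a(\phi_\sigma\otimes\chi_c)$.
\begin{enumerate}[(1).]
\item $J_j(\sigma)=0$ if $\kappa+2j<a$.
\item \textbf{(Newforms and oldforms)} Suppose that $J(\sigma)\ne0$. Then $a=\kappa+2j_0$ for an integer $j_0\ge0$, the space $J_{j_0}(\sigma)$ is a line $\C y_0$, and
\[
J_{j_0+d}(\sigma)=\HH_{\le d}\,y_0\qquad(d\ge0).
\]
\item If $\sigma$ is generic, then $J(\sigma)\neq0$, and the vectors $T_\lambda y_0$ with $d\ge\lambda_1\ge\dots\ge\lambda_n\ge0$ form a basis of $J_{j_0+d}(\sigma)$. In particular $\dim J_{j_0+d}(\sigma)=\binom{n+d}{n}$.
\item If $\sigma$ is tempered and not generic, then $J(\sigma)=0$.
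\item \textbf{(Whittaker functional)} If $\sigma$ is generic, then $\widetilde\ell(z_{j_0}y_0)\ne0$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The newform is a test vector for all unramified Fourier--Jacobi periods. Let $\rho$ be an irreducible genuine representation of $\Mp(W)$ with a spherical vector $w\ne0$, and let $B$ be a nonzero invariant functional on $\sigma\otimes\omega_c\otimes\rho$. Then $B(\,\cdot\otimes w)$ is a nonzero $\HH$-eigenfunctional on $J(\sigma)=\HH y_0$. So $B(y_0\otimes w)\ne0$.
\item We do not determine which representations that are neither generic nor tempered satisfy the hypothesis of (2). We also make no claim for $p=2$.
\end{enumerate}
\end{remark}

\section{Construction for even orthogonal groups}
\subsection{Two Hecke modules}
For a representation $\pi$ of $G$, let $M(\pi)$ be the space of $G$-equivariant maps $\Phi:\LL^+\to\pi$ that vanish on all lattices of large depth. The operators $T_\lambda$ make it an $R^+$-module. Let $M_{\le j}(\pi)$ be the subspace of maps supported in depth at most $j$, and put
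\[
\rho_j(\Phi)=\Phi(\iota_j(\Lambda^-)).
\]
By Lemma \ref{orbits}, the maps $\rho_j$ identify $M(\pi)$ with $\bigoplus_{j\ge0}\pi^{K_j}$. In particular $M$ is an exact functor. Averaging over $G$ and over $H$ gives isomorphisms of Hecke modules
\begin{equation}\label{coinv}
(C_c(\LL^+)\otimes\pi)_G\cong M(\pi),\qquad (C_c(\LL^-)\otimes\pi)_H\cong\pi^{K^-}.
\end{equation}
The first one respects the decomposition by depth.

\begin{lemma}\label{top}
Let $\Phi\in M_{\le j}(\pi)$ and $\lambda=(d,\lambda_1,\dots,\lambda_n)$, and put $\lambda^\flat=(\lambda_1,\dots,\lambda_n)$. Then $T_\lambda\Phi\in M_{\le j+d}(\pi)$ and
\[
\rho_{j+d}(T_\lambda\Phi)=T_{\lambda^\flat}\,\rho_j(\Phi).
\]
\end{lemma}
\begin{proof}
If $\inv(\Lambda,\Lambda')=\lambda$, the depths of $\Lambda$ and $\Lambda'$ differ by at most $d$. This gives the first claim.

Now take $\Lambda=\iota_{j+d}(\Lambda^-)$ and suppose that $\Phi(\Lambda')\ne0$. Then $\varpi^je\in\Lambda'$. Also $\varpi^{-j}v_0\in\varpi^d\Lambda\subset\Lambda'$. Therefore
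\[
\varpi^jv_0^*=\varpi^je-c\varpi^{2j}\cdot\varpi^{-j}v_0\in\Lambda'.
\]
The unimodular plane spanned by $\varpi^{-j}v_0$ and $\varpi^jv_0^*$ splits off, so $\Lambda'=\iota_j(\Lambda'')$ with $\Lambda''\in\LL^-$. Comparing elementary divisors, we see that $\inv(\Lambda,\iota_j(\Lambda''))=\lambda$ if and only if $\inv(\Lambda^-,\Lambda'')=\lambda^\flat$. The formula follows, since $\iota_j$ is $H$-equivariant.
\end{proof}

By a \emph{standard module} of a special orthogonal group we mean an induced representation
\begin{equation}\label{standard}
\Pi=\tau_1|\cdot|^{s_1}\times\dots\times\tau_k|\cdot|^{s_k}\rtimes\pi_0,\qquad s_1\ge\dots\ge s_k\ge0,
\end{equation}
where the $\tau_i$ and $\pi_0$ are irreducible and tempered. We need the following theorem of M\oe glin--Waldspurger \cite[Proposition 1.3]{MW}. Let $\Pi,\Pi'$ be standard modules for a Gross--Prasad pair of special orthogonal groups, with tempered parts $\pi_0,\pi_0'$. Then the Gross--Prasad multiplicities satisfy
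\begin{equation}\label{MW}
m(\Pi,\Pi'^\vee)=m(\pi_0,\pi_0')\le1 .
\end{equation}
In codimension one, the left side is the dimension of the space of invariant bilinear forms on $\Pi\times\Pi'$.

\begin{proposition}\label{free}
Let $\Pi$ be a standard module of $G$ and $w=\dim\Hom_U(\Pi,\mu)$. Then $w\le1$. The $R^+$-module $M(\Pi)$ and the $R^-$-module $\Pi^{K^-}$ are both free of rank $w$.
\end{proposition}
\begin{proof}
Let $\mathbf 1$ be the representation of the trivial group $\SO(Fv_\circ)$. The Gross--Prasad model for the pair $(V,Fv_\circ)$ is the $\mu$-Whittaker model. So $w=m(\pi_0,\mathbf 1)\le1$ by \eqref{MW}.

Let $\mathfrak m$ be a maximal ideal of $R^\pm$. By Lemma \ref{universal}, the quotient $C_c(\LL^\pm)/\mathfrak mC_c(\LL^\pm)$ is a standard module $I$ of $\SO(V^\pm)$ with tempered part $\mathbf 1$. By \eqref{coinv}, the fibre of our module at $\mathfrak m$ is dual to the space of invariant bilinear forms on $I\times\Pi$. By \eqref{MW}, it has dimension $m(\pi_0,\mathbf 1)=w$.

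Both modules are finitely generated, by Lemma \ref{fg}. A finitely generated module over a polynomial ring with constant fibre dimension is projective, and a projective module of rank at most one over such a ring is free.
\end{proof}

\subsection{Counting dimensions}
\begin{proposition}\label{count}
Let $\Pi$ be a standard module with $w=1$, and let $j_0$ be minimal with $\Pi^{K_{j_0}}\ne0$. There are $\xi_0\in\Pi^{K_{j_0}}$ and $\Phi_0\in M_{\le j_0}(\Pi)$ such that, for all $d\ge0$,
\[
\Pi^{K_{j_0+d}}=R^-_{\le d}\,\xi_0,\qquad M_{\le j_0+d}(\Pi)=R^+_{\le d}\,\Phi_0 .
\]
The vector $\xi_0$ is a basis of the $R^-$-module $\Pi^{K^-}$.
\end{proposition}
\begin{proof}
Let $\Phi_0$ generate $M(\Pi)$. Let $j_1$ be the largest depth in its support, and put $\xi_0=\rho_{j_1}(\Phi_0)\ne0$. Take $T=\sum c_\lambda T_\lambda$ in $R^+_{\le d}$ but not in $R^+_{\le d-1}$, and put
\[
T^\flat=\sum_{\lambda_0=d}c_\lambda T_{\lambda^\flat}\ne0.
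\]
By Lemma \ref{top}, $T\Phi_0$ lies in $M_{\le j_1+d}(\Pi)$ and $\rho_{j_1+d}(T\Phi_0)=T^\flat\xi_0$. This vector is nonzero because $\Pi^{K^-}$ is torsion-free. So the largest depth in the support of $T\Phi_0$ is exactly $j_1+d$.

Every nonzero element of $M(\Pi)$ has the form $T\Phi_0$. Hence $j_1=j_0$ and $M_{\le j_0+d}(\Pi)=R^+_{\le d}\Phi_0$. Applying $\rho_{j_0+d}$ gives $\Pi^{K_{j_0+d}}=R^-_{\le d}\xi_0$. The union over $d$ gives the last claim.
\end{proof}

\subsection{The Whittaker functional}
Let $\pi\in\Irr(G)$ be generic. It is a standard module by \cite{Mu}, so $j_0$ and $\xi_0$ are defined.

Put $Y=X+Fv_0$, with ordered basis $v_1,\dots,v_n,v_0$, and let $Y^*$ be the span of $v_0^*,\dots,v_n^*$. A subscript $\oo$ denotes the intersection with $\Lambda^+$. The group $K_j'=t_jK_jt_j^{-1}$ is the stabilizer in $G$ of
\[
\Lambda_j=\pp^{-j}Y_\oo\oplus\oo v_\circ\oplus\pp^jY^*_\oo .
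\]
It contains $\GL_n(\oo)$. For $y\in X_\oo$ it also contains the element
\[
x\longmapsto x+\langle x,e'\rangle y-\langle x,y\rangle e'+c\langle x,y\rangle y
\]
of $U$, which sends $v_0$ to $v_0+y$. It follows that for $\xi\in\pi^{K_j}$,
\begin{equation}\label{support}
W_\xi(\varpi^\lambda t_j)=0\quad\text{unless}\quad\lambda_1\ge\dots\ge\lambda_n\ge0 .
\end{equation}

\begin{lemma}\label{highlevel}
For all large $j$ there is $\xi\in\pi^{K_j}$ with $W_\xi(t_j)\ne0$.
\end{lemma}
\begin{proof}
The stabilizer $S$ of $Y$ in $G$ is the product of $\GL(X)$ and the unipotent radical of the stabilizer of $X$. Restriction to $Y$ maps $S$ onto $P_{n+1}$, and the kernel of this map lies in $\ker\mu$. By \eqref{kirillov}, there is $\eta\in\pi$ such that $W_\eta|_S$, viewed as a function on $P_{n+1}$, is supported on $U_{n+1}P_{n+1}(\oo)$ and equals $1$ on $P_{n+1}(\oo)$. We claim that for large $j$, the function $W_\eta$ takes only the values $0$ and $1$ on $K_j'$. Since $W_\eta(1)=1$, we can then take $\xi=\pi(t_j^{-1})\int_{K_j'}\pi(k)\eta\,dk$.

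Write an element $g\in G$ in an Iwasawa decomposition. If $W_\eta(g)\ne0$, the simple roots are bounded on its torus component, and hence so are the eigenvalues of that component on $X$. So there is $C>0$ such that
\begin{equation}\label{wedge}
W_\eta(g)\ne0\ \Longrightarrow\ \|g^{-1}(v_1\wedge\dots\wedge v_n)\|\ge C,
\end{equation}
where the norm is defined by $\Lambda^+$. Fix a compact open subgroup $\Gamma\subset G$ that fixes $\eta$ and stabilizes $\Lambda^+$. Both $G/S$ and the variety of maximal isotropic subspaces of $V^+$ have dimension $(n+1)(n+2)/2$. Hence the orbit $\Gamma Y$ is a neighbourhood of $Y$ in this variety.

Let $k\in K_j'$ with $W_\eta(k)\ne0$. We have $k^{-1}Y_\oo\subset\varpi^j\Lambda_j\subset Y_\oo+\pp^j\Lambda^+$. So $k^{-1}|_{Y_\oo}$ is congruent modulo $\pp^j$ to some $B\in\End(Y_\oo)$. As $k$ fixes $e$, the last row of $B$ is congruent to $(0,\dots,0,1)$. For large $j$, \eqref{wedge} therefore gives $|\det B|\ge C$. Thus $k^{-1}Y$ is the graph of a map of norm at most $C^{-1}q^{-j}$, and it lies in $\Gamma Y$ once $j$ is large, uniformly in $k$.

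So $k=s\gamma$ with $s\in S$ and $\gamma\in\Gamma$, and $W_\eta(k)=W_\eta(s)$. We have
\[
s^{-1}Y_\oo=\gamma k^{-1}Y_\oo\subset Y\cap\Lambda^+=Y_\oo .
\]
Moreover $W_\eta(s)\ne0$ forces $|\det(s|_Y)|=1$. Hence $s|_Y\in P_{n+1}(\oo)$ and $W_\eta(k)=1$.
\end{proof}

\begin{proposition}\label{nonzero}
We have $W_{\xi_0}(t_{j_0})\ne0$.
\end{proposition}
\begin{proof}
Take $j=j_0+d$ and $\xi$ as in Lemma \ref{highlevel}. By Proposition \ref{count}, $\xi=T\xi_0$ with $T\in R^-_{\le d}$. The support of $T$ is a finite union of cosets $u\varpi^\nu K^-$ with $u\in U_H$ and all $|\nu_i|\le d$. So $W_\xi(t_j)$ is a linear combination of the numbers $W_{\xi_0}(\varpi^{\nu-(d,\dots,d)}t_{j_0})$. By \eqref{support}, these vanish unless $\nu=(d,\dots,d)$. Hence $W_\xi(t_j)$ is a multiple of $W_{\xi_0}(t_{j_0})$.
\end{proof}

\section{Comparison with the conductor}
\subsection{Local factors}
Let $\pi\in\Irr(G)$ be tempered and generic. Let $\tau$ be a unitary unramified principal series of $\GL_n(F)$, with Satake parameters $\alpha_1,\dots,\alpha_n$ of absolute value $1$. Put
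\[
z=q^{1/2-s},\qquad x=(\alpha_1z,\dots,\alpha_nz).
\]
Let $I(x)$ be the representation of $H$ induced from $\tau|\det|^{s-1/2}$, with $\tau$ realized in its $\psi^{-1}$-Whittaker model. We view its elements as scalar functions on $H$. The Rankin--Selberg integral for $G\times\GL_n$ is
\[
\Psi(\xi,f)=\int_{U_H\backslash H}W_\xi(h)f(h)\,dh,\qquad \xi\in\pi,\ f\in I(x).
\]
It converges absolutely for $\Re s>0$. Indeed, tempered Whittaker functions are bounded by the square root of the modular character, up to logarithmic factors \cite{LM}. So the integral is dominated by sums of the form $\sum_\lambda|\det\varpi^\lambda|^{\Re s}(1+\|\lambda\|)^N$, with all $\lambda_i$ bounded below.

We use the following results of Kaplan \cite{Ka1,Ka2}. The integral is rational in $z$ on rational sections. At each $s$ in the region of convergence, it is a nonzero $H$-invariant bilinear form. If $\mathcal M:I(x)\to I(x^{-1})$ is the standard intertwining operator, then
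\begin{equation}\label{FE}
\Psi(\xi,\mathcal Mf)=C\,z^{b}\,\frac{\gamma(s,\pi\times\tau,\psi)}{\gamma(2s-1,\tau,\Sym^2,\psi)}\,\Psi(\xi,f).
\end{equation}
Here the $\gamma$-factors are Shahidi's, $C\ne0$ does not depend on $s$, and the integer $b$ does not depend on $\pi$. We shall not need the explicit value of the normalizing factor $Cz^b$.

Finally, $\gamma(s,\pi\times\tau,\psi)$ is a product of $n$ standard $\gamma$-factors of $\pi$ twisted by unramified characters. These agree with the doubling $\gamma$-factors \cite{LR}, and hence with those of $\phi_\pi$; see \cite[\S4]{CZ}.

\subsection{The tempered case}
\begin{proposition}\label{tempered}
For tempered generic $\pi$ we have $a(\phi_\pi)=\kappa+2j_0$, and the identity in Theorem \ref{mainO}(5) holds.
\end{proposition}
\begin{proof}
Let $f_x\in I(x)$ be the $K^-$-fixed vector with $f_x(1)=1$. By the Iwasawa decomposition and the Casselman--Shalika formula \cite{CS},
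\[
\Psi(\xi_0,f_x)=\sum_{\lambda_1\ge\dots\ge\lambda_n\ge-j_0}W_{\xi_0}(\varpi^\lambda)\,\delta_H^{-1/2}(\varpi^\lambda)\,s_\lambda(x).
\]
Consider the following rational function of $z$:
\[
Z(x)=(x_1\cdots x_n)^{j_0}\,\Psi(\xi_0,f_x)\,\frac{\prod_iP_{\phi_\pi}(q^{-1/2}x_i)}{\prod_{i\le k}(1-q^{-1}x_ix_k)} .
\]

We claim that $Z(x)$ has neither zeros nor poles in the disc $|z|\le1$. This is true of the last factor, since $\phi_\pi$ is tempered. The product of the other two factors is a power series in $z$ that converges for $|z|<q^{1/2}$. Its constant term is nonzero by Proposition \ref{nonzero}. For $0<|z|\le1$, the vector $f_x$ generates $I(x)$, by Lemma \ref{universal}. So $\Psi(\cdot,f_x)$ is a nonzero $R^-$-eigenfunctional on $\pi^{K^-}=R^-\xi_0$, and it cannot vanish on $\xi_0$. This proves the claim.

By the Gindikin--Karpelevich formula, $\mathcal Mf_x$ is a nonzero constant times
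\[
\frac{L(2s-1,\tau,\Sym^2)}{L(2s,\tau,\Sym^2)}\,f_{x^{-1}} .
\]
Substituting in \eqref{FE}, we get
\[
Z(x^{-1})=C'\,z^{\,b+n(a(\phi_\pi)-2j_0)}\,Z(x),\qquad C'\ne0 .
\]
By the claim applied to $\tau^\vee$, the left side has neither zeros nor poles for $|z|\ge1$. So $Z(x)$ has none in $\C$, and it is constant in $z$. For the same reason $Z(x^{-1})$ is constant. The value at $z=0$ gives the identity of Theorem \ref{mainO}(5), since the $\alpha_i$ are arbitrary points of the unit circle. We also obtain
\[
a(\phi_\pi)-2j_0=-b/n ,
\]
and the right side does not depend on $\pi$.

To evaluate it, induce unitary unramified characters $\chi_1,\dots,\chi_n$ in general position, together with the trivial character of $\SO(Fv_\circ+Fe')$. The result is irreducible, tempered and generic. Its parameter is $\bigoplus_i(\chi_i\oplus\chi_i^{-1})\oplus1\oplus\chi_c$, which has conductor $\kappa$. It has a nonzero $K_0$-fixed vector, because the inducing character is trivial on compact subgroups. Hence $-b/n=\kappa$.
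\end{proof}

\subsection{From tempered to non-tempered}
Let $\pi\in\Irr(G)$ be the Langlands quotient of a standard module $\Pi$ as in \eqref{standard}. If $\pi$ is tempered or generic, then $\Pi=\pi$.

\begin{proposition}\label{level}
If $\Hom_U(\Pi,\mu)\ne0$, the integer $j_0$ attached to $\Pi$ satisfies $a(\phi_\pi)=\kappa+2j_0$.
\end{proposition}
\begin{proof}
For $\mathbf s\in\C^k$, let $\Pi_{\mathbf s}$ be the representation \eqref{standard} with exponents $\mathbf s$. Unramified characters are trivial on compact subgroups, so $\dim\Pi_{\mathbf s}^{K_j}$ does not depend on $\mathbf s$. For purely imaginary $\mathbf s$ in general position, $\Pi_{\mathbf s}$ is irreducible, tempered and generic. Its parameter differs from $\phi_\pi$ by unramified twists of the summands, so it has the same conductor. Now apply Proposition \ref{tempered}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainO}]
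If $\Hom_U(\Pi,\mu)=0$, then $\pi^{K^-}=0$ by Proposition \ref{free}. This proves (4), and also (1) in this case. Otherwise, Propositions \ref{count} and \ref{level} describe every $\Pi^{K_j}$. The surjections $\Pi^{K_j}\to\pi^{K_j}$ give (1) and (2). When $\pi$ is generic they are isomorphisms, which gives (3).

The first part of (5) is Proposition \ref{nonzero}. For the identity, note that the lines $\Pi_{\mathbf s}^{K_{j_0}}$ are spanned by a nowhere vanishing holomorphic section, and that the Jacquet integral is a nowhere vanishing holomorphic family of Whittaker functionals \cite{CS,Sh}. After multiplication by $W_{\xi_0}(t_{j_0})$, each coefficient of the identity becomes an equality of entire functions of $\mathbf s$. It holds for imaginary $\mathbf s$ in general position by Proposition \ref{tempered}, and hence for all $\mathbf s$.
\end{proof}

\section{Transfer to symplectic groups}
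In this section $\sigma\in\Irr(\SP(W))$. We prove parts (1)--(4) of Theorem \ref{mainSp}.

\subsection{The smaller space}
\begin{proposition}\label{down}
There is an isomorphism $J(\sigma)\cong\Theta(\sigma)^{\mathrm O(\Lambda^-)}$ that is equivariant for an isomorphism of algebras $\HH\cong R^-$.
\end{proposition}
\begin{proof}
Let $\mathcal C$ be the space of compactly supported genuine functions on $\Mp(W)/K_W$. By Lemma \ref{unramified}(i), the map $f\mapsto f\cdot\varphi_{\Lambda^-}$ is a surjection
\[
\mathcal C\longrightarrow\omega_{-V^-}^{\mathrm O(\Lambda^-)} .
\]
Suppose that $f$ is in its kernel, and put $f^*(g)=\overline{f(g^{-1})}$. Then $f^**f\in\HH$ kills $\varphi_{\Lambda^-}$, so it is zero by Lemma \ref{unramified}(iii). Its value at $1$ is $\|f\|_2^2$, so $f=0$. Thus the map is an isomorphism. Under it, $T\in R^-$ acts as right convolution by $r_{-V^-}(T)$.

Since $-V\cong Fe\oplus(-V^-)$, \eqref{bigtheta} now gives
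\[
\Theta(\sigma)^{\mathrm O(\Lambda^-)}\cong(\sigma\otimes\omega_c\otimes\mathcal C)_{\Mp(W)}\cong(\sigma\otimes\omega_c)_{K_W}\cong J(\sigma).
\]
The equivariance follows because $r_{-V^-}$ is an isomorphism.
\end{proof}

\subsection{The larger space}
Suppose that $\Theta(\sigma)\ne0$. Since $\theta(\sigma)$ is self-dual, there is a nonzero map $\omega_V\otimes\theta(\sigma)\to\sigma$ that is $\mathrm O(V)$-invariant and $\SP(W)$-equivariant. Choose an irreducible constituent $\pi$ of $\theta(\sigma)|_G$ on which this map is nonzero. As $\sigma$ is irreducible, we get a surjection $\omega_V\otimes\pi\to\sigma$. Tensoring with $\omega_c$ gives a $G$-invariant surjection
\[
\mathcal T:\omega_{V^+}\otimes\pi\longrightarrow\sigma\otimes\omega_c .
\]
It commutes with $\Mp(W)$ and with the Heisenberg group of $Fe\otimes W$.

\begin{proposition}\label{up}
There is a surjection $\mathcal P:M(\pi)\to J(\sigma)$ such that
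\[
\mathcal P(T\Phi)=r_{V^+}(T)\,\mathcal P(\Phi)\quad(T\in R^+),\qquad \mathcal P(M_{\le j}(\pi))=J_j(\sigma)\quad(j\ge0).
\]
\end{proposition}
\begin{proof}
Using \eqref{coinv}, define $\mathcal P$ by sending the class of $1_{\{\Lambda\}}\otimes\xi$ to $\mathcal T(\varphi_\Lambda\otimes\xi)$. Taking $K_W$-invariants is exact, so $\mathcal P$ is surjective by Lemma \ref{unramified}(i). It is equivariant by Lemma \ref{unramified}(ii).

Let $\mathcal E_j$ denote averaging over $\pp^je\otimes A$. It commutes with $K_W$ and with $\mathcal T$, and $J_j(\sigma)=\mathcal E_jJ(\sigma)$. So $J_j(\sigma)$ is spanned by the vectors $\mathcal T(\mathcal E_j\varphi_\Lambda\otimes\xi)$. If $\Lambda$ has depth at most $j$, then $\mathcal E_j\varphi_\Lambda=\varphi_\Lambda$. It remains to show that for every $\Lambda$, the vector $\mathcal E_j\varphi_\Lambda$ is a multiple of some $\varphi_{\Lambda'}$ with $\Lambda'$ of depth at most $j$.

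Put $D=\{x\in V^+\mid\langle x,\varpi^je\rangle\in\oo\}$, which contains $\pp^je$, and
\[
\Lambda'=(\Lambda\cap D)+\pp^je .
\]
The dual of $\Lambda'$ is $(\Lambda+\pp^je)\cap D=\Lambda'$. So $\Lambda'$ lies in $\LL^+$, and its depth is at most $j$. The actions of $(\Lambda\cap D)\otimes A$ and $\pp^je\otimes A$ commute. Hence $\mathcal E_j\varphi_\Lambda$ is fixed by both groups, and so by $\Lambda'\otimes A$. By Subsection \ref{weil}, it is a multiple of $\varphi_{\Lambda'}$.
\end{proof}

\subsection{Counting dimensions}
\begin{proof}[Proof of Theorem \ref{mainSp}(1), (2), (4)]
We may assume that $J(\sigma)\ne0$. Then $\Theta(\sigma)\ne0$ by Proposition \ref{down}, so $\pi$ and $\mathcal P$ are defined. By Lemma \ref{theta}(i), $a(\phi_\pi)=a$.

Let $\Pi$ be the standard module with Langlands quotient $\pi$. The composite $M(\Pi)\to M(\pi)\to J(\sigma)$ maps $M_{\le j}(\Pi)$ onto $J_j(\sigma)$ for each $j$. In particular $M(\Pi)\ne0$, so $\Hom_U(\Pi,\mu)\neq0$. By Proposition \ref{level}, $a=\kappa+2j_0$, and $J_j(\sigma)=0$ for $j<j_0$. Let $y_0$ be the image of $\Phi_0$. Proposition \ref{count} and \eqref{filtered} give
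\[
J_{j_0+d}(\sigma)=r_{V^+}(R^+_{\le d})\,y_0=\HH_{\le d}\,y_0 .
\]
Since $J(\sigma)\ne0$, we have $y_0\ne0$. This proves (1) and (2).

If $\sigma$ is tempered, then $\pi$ is tempered, so $\pi=\Pi$ is generic. Then $\sigma$ is generic by Lemma \ref{theta}(ii). This proves (4).
\end{proof}

Part (2) gives the upper bound $\dim J_{j_0+d}(\sigma)\le\binom{n+d}{n}$. The lower bound comes from $V^-$.

\begin{proof}[Proof of Theorem \ref{mainSp}(3)]
Let $\sigma$ be generic. The functor of $(U,\mu)$-coinvariants is exact. So by Lemma \ref{theta}(ii), $\Theta(\sigma)$ has an irreducible subquotient $\pi'$ for which $\Hom_U(\pi',\mu)$ is a line fixed by $\epsilon$. The restriction $\pi'|_G$ is irreducible, since otherwise $\epsilon$ would exchange its two summands and this space would have even dimension.

Let $\xi_0'\in\pi'^{K_{j'}}$ be the newform of $\pi'|_G$. It is an eigenvector of $\epsilon$. The eigenvalue is $1$, because $\epsilon$ commutes with $t_{j'}$ and $W_{\xi_0'}(t_{j'})\ne0$. So $\xi_0'$ is fixed by $\mathrm O(\Lambda^-)=K^-\times\{\pm1_{V^-}\}$. Since $-1_{V^-}$ commutes with $H$, Proposition \ref{count} shows that
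\[
\pi'^{\,\mathrm O(\Lambda^-)}=R^-\xi_0'\cong R^- .
\]
Thus $\Theta(\sigma)^{\mathrm O(\Lambda^-)}$ has a subquotient isomorphic to $R^-$. By Proposition \ref{down}, $J(\sigma)$ is a faithful $\HH$-module. In particular it is nonzero, and it equals $\HH y_0$ by (2). Hence $T\mapsto Ty_0$ is injective, and (3) follows.
\end{proof}

\section{Completion of the proof}
It remains to prove Theorem \ref{mainSp}(5). Let $\sigma$ be generic, and put $W_\xi(g)=\ell(\sigma(g)\xi)$. The functional $\widetilde\ell$ is invariant under every $\mathbf n(b)$, and it transforms by $\psi$ under $\mathbf m(U_n)$. Together with the support of the functions in $S_j$, this shows that for $y\in J_j(\sigma)$,
\[
\widetilde\ell(\mathbf m(\varpi^\lambda)z_jy)=0\quad\text{unless}\quad\lambda_1\ge\dots\ge\lambda_n\ge0 .
\]
We know that $J_{j_0+d}(\sigma)=\HH_{\le d}y_0$. So the proof of Proposition \ref{nonzero} shows that $\widetilde\ell(z_jy)$ is a multiple of $\widetilde\ell(z_{j_0}y_0)$ for all $j\ge j_0$ and $y\in J_j(\sigma)$. The following lemma therefore suffices.

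\begin{lemma}
For all large $j$ there is $y\in J_j(\sigma)$ with $\widetilde\ell(z_jy)\ne0$.
\end{lemma}
\begin{proof}
We first choose a vector in $\sigma$. Put $\Gamma_k=1+\pp^kM_n(\oo)$. By \eqref{kirillov}, there is $\xi_1$ such that the function $a\mapsto W_{\xi_1}(\mathbf m(a))$ on $P_n$ is supported on $U_n(P_n\cap\Gamma_1)$ and equals $1$ on $P_n\cap\Gamma_1$. Choose $k\ge1$ such that $\mathbf m(\Gamma_k)$ fixes $\xi_1$, and put $\Gamma=(P_n\cap\Gamma_1)\Gamma_k$.

Replacing $\xi_1$ by $\xi=\int\beta(b)\sigma(\mathbf n(b))\xi_1\,db$, for a Schwartz function $\beta$, multiplies $W_{\xi_1}(\mathbf m(a))$ by an arbitrary Schwartz function of the symmetric matrix ${}^t(\mathbf ea)(\mathbf ea)$. We take this factor to be $1$ if $\mathbf ea\in\pm\mathbf e+\pp^k\oo^n$, and $0$ otherwise. Then the function $a\mapsto W_\xi(\mathbf m(a))$ on $\GL_n(F)$ is supported on $\pm U_n\Gamma$ and equals $1$ on $U_n(\oo)\Gamma$.

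Put $K'=z_jK_Wz_j^{-1}$. The space $z_jS_j$ consists of the functions on $(\oo/\pp^{\kappa+2j})^n$, so it contains the characteristic function $\varphi$ of $\mathbf e+\pp^{\kappa+2j}\oo^n$. Define $y\in J_j(\sigma)$ by $z_jy=\int_{K'}g(\xi\otimes\varphi)\,dg$. Then
\begin{equation}\label{integral}
\widetilde\ell(z_jy)=\int_{K'}W_\xi(g)\,(\omega_c(g)\varphi)(\mathbf e)\,dg .
\end{equation}

Let $g\in K'$ have lower blocks $(g_3,g_4)$. Then $g_4$ is integral and $g_3\equiv0\bmod\pp^{2j}$. Suppose that $W_\xi(g)\ne0$. As in \eqref{wedge}, some $n\times n$ minor of $(g_3,g_4)$ has absolute value at least a constant $C>0$ that does not depend on $j$. For large $j$ this minor must be $\det g_4$. Thus
\[
g=\mathbf n(b)\,\mathbf m(a)\,\bar{\mathbf n}(g_4^{-1}g_3),\qquad a={}^tg_4^{-1},
\]
and the last factor fixes $\xi$ when $j$ is large. Hence $a\in\pm U_n\Gamma$. Since $a^{-1}$ is integral and $|\det a|=1$, we get $a\in\pm U_n(\oo)\Gamma$, and all three factors lie in $K'$.

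On this open subset of $K'$, the Haar measure is the product of the Haar measures of the three factors. The integrand in \eqref{integral} does not depend on $b$. The elements $\bar{\mathbf n}(b')$ act on Fourier transforms by multiplication by characters of second degree. Consequently, averaging over those that lie in $K'$ is the same as averaging over translations by $\pp^j\oo^n$. It turns $\varphi$ into a positive multiple of the characteristic function $\varphi'$ of $\mathbf e+\pp^j\oo^n$.

For $a\in-U_n(\oo)\Gamma$ we have $\varphi'(\mathbf ea)=0$. The pro-$p$ group $U_n(\oo)\Gamma$ has a unique lift to $\Mp(W)$, and it acts on $\mathscr S(F^n)$ by linear substitutions. So \eqref{integral} is a positive multiple of
\[
\int_{U_n(\oo)\Gamma}\varphi'(\mathbf ea)\,da>0 .\qedhere
\]
\end{proof}

Theorem \ref{mainSp} is now proved.

\appendix
\section{Two lemmas on Hecke modules}
The first lemma is essentially due to Kato \cite{Kat}. We include a proof. Call an unramified character $\chi=|\cdot|^{s_1}\otimes\dots\otimes|\cdot|^{s_r}$ of the diagonal torus of $\SO(V^\pm)$ \emph{dominant} if $\Re s_1\ge\dots\ge\Re s_r\ge0$. The principal series $I(\chi)$ is then a standard module. Every maximal ideal of $R^\pm$ is the annihilator $\mathfrak m_\chi$ of the spherical vector of $I(\chi)$ for some dominant $\chi$.

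\begin{lemma}\label{universal}
If $\chi$ is dominant, then $I(\chi)$ is generated by its spherical vector, and
\[
C_c(\LL^\pm)/\mathfrak m_\chi C_c(\LL^\pm)\cong I(\chi).
\]
\end{lemma}
\begin{proof}
Unitary unramified principal series of general linear groups and of split odd special orthogonal groups are irreducible \cite{Ke}. So $I(\chi)$ has a unique irreducible quotient, by the Langlands classification. This quotient is spherical, by the Gindikin--Karpelevich formula. Hence the spherical vector generates $I(\chi)$, and we get a surjection from the left side to the right side.

Let $\mathcal A$ be the group algebra of the cocharacter lattice and $\mathcal W$ the Weyl group. By Bernstein's presentation, the Iwahori invariants of $C_c(\LL^\pm)$ form a free $\mathcal A$-module of rank one, on which $R^\pm$ acts as $\mathcal A^{\mathcal W}$ \cite{HKP}. The dual group is simply connected, so $\mathcal A$ is free of rank $|\mathcal W|$ over $\mathcal A^{\mathcal W}$ \cite{St}. Thus the Iwahori invariants on both sides have dimension $|\mathcal W|$, and the kernel of the surjection has no Iwahori invariants. It is a subrepresentation of a representation generated by its Iwahori invariants, so it is zero \cite{Bo}.
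\end{proof}

\begin{lemma}\label{fg}
If $\Pi$ has finite length, then $M(\Pi)$ is finitely generated over $R^+$ and $\Pi^{K^-}$ is finitely generated over $R^-$.
\end{lemma}
\begin{proof}
We use \cite[Theorem A]{AAG}. Let $G_2$ be an algebraic subgroup of a reductive group $G_1$. Suppose that $G_2$ has finitely many orbits on each flag variety of $G_1$, and that $\Hom_{G_2}(\rho,\C)$ is finite-dimensional for all $\rho\in\Irr(G_1)$. The theorem says that for each compact open $K_1\subset G_1$, the space $C_c^\infty(G_1/G_2)^{K_1}$ is finitely generated over the Hecke algebra of $(G_1,K_1)$. The hypotheses hold for the spherical pairs $(\SO(V^+)\times G,G)$ and $(G\times H,H)$; see \cite{AGRS} for the multiplicities.

Choose a compact open $K\subset G$ such that the finite-dimensional space $\Pi^K$ generates $\Pi$, and let $\HH_K$ be the Hecke algebra of $(G,K)$. Then $C_c(\LL^+)^K$ has finitely many generators $f_i$ over $R^+\otimes\HH_K$. The space $(C_c(\LL^+)\otimes\Pi)_G$ is spanned by the image of $C_c(\LL^+)^K\otimes\Pi^K$, and in it the action of $\HH_K$ can be moved from the first factor to the second. So the spaces $f_i\otimes\Pi^K$ generate $M(\Pi)$ over $R^+$.

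Likewise $C_c(K^-\backslash G/K)$ has finitely many generators $f_i'$ over $R^-\otimes\HH_K$, and the spaces $\Pi(f_i')\Pi^K$ generate $\Pi^{K^-}$ over $R^-$.
\end{proof}

\end{document}
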